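\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{tho}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\vep}{\varepsilon}

\title{\bf\large Global existence of renormalized solutions to the 3-D Boltzmann equation with large non-decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent{\bf Abstract} - We prove that the Boltzmann equation for hard spheres, and for hard potentials with Grad's cutoff, has a global renormalized solution for every initial datum that lies below a Maxwellian and whose local oscillation tends to zero at spatial infinity. An arbitrary perturbation of finite entropy may be added. The datum need not be small, need not have a limit at infinity and need not be near local equilibrium there. No rate is imposed on the oscillation. The main tool is an entropy inequality that compares a large solution with any solution having a Maxwellian upper bound.

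\medskip\noindent{\it Keywords}. Boltzmann equation, non-decaying data, renormalized solution, global existence}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{BE}
f_t+v\cdot\nabla_xf=Q(f)\ \mbox{ in }(0,T)\times\Omega\times\R^3,\qquad f=f_0\ \mbox{ on }\{0\}\times\Omega\times\R^3 .
\end{equation}
The main case is $\Omega=\R^3$, but $\Omega$ may also be $\R^2\times\T$ or $\R\times\T^2$, with $\T=\R/\mathbb Z$. The collision operator is $Q(f):=Q^+(f,f)-Q^-(f,f)$, where
$$
Q^+(f,g):=\int_{\R^3\times S^2}Bf'g'_*\,dv_*d\sigma,\quad Q^-(f,g):=fLg,\quad Lg:=\int_{\R^3\times S^2}Bg_*\,dv_*d\sigma .
$$
The symbols $g_*,g',g'_*$ stand for the values of $g$ at $v_*$ and at
$$
v'=\tfrac12(v+v_*)+\tfrac12|v-v_*|\sigma,\qquad v'_*=\tfrac12(v+v_*)-\tfrac12|v-v_*|\sigma .
$$
The kernel $B$ is a Borel function of $|v-v_*|$ and $(v-v_*)\cdot\sigma$ such that
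\begin{equation}\label{KER}
0\le B\le B_0(1+|v-v_*|).
\end{equation}
This includes hard spheres, as well as hard potentials and Maxwell molecules with Grad's cutoff. We are interested in solutions defined for all $t>0$ when the gas fills the whole space and $f_0$ is large.

The theory for large data begins with DiPerna and Lions \cite{DL}, who construct global renormalized solutions for a gas of finite mass, energy and entropy. Mischler and Perthame \cite{MP} allow infinite energy. Lions \cite{L1} treats a gas that is Maxwellian at infinity, replacing the entropy by the relative entropy. In these works the gas approaches vacuum or equilibrium fast enough for an entropy integral to converge, and the a priori bounds come from that integral.

For data that are merely bounded by a Maxwellian, solutions exist for a short time. This goes back to Kaniel and Shinbrot \cite{KS}. Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} construct local classical solutions, with or without cutoff, prescribing no behaviour at infinity. The global results in classes of bounded functions need a small quantity. It can be the distance from equilibrium \cite{U}, from vacuum \cite{IS} or from a local Maxwellian \cite{AG}, the spatial gradient \cite{AEP}, or the relative entropy \cite{DHWY}. For different states at infinity it is the strength of the waves; see for instance \cite{CKK}. A recent account of the large data problem in these classes is given in \cite{HJKLP}.

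As far as we know, it has remained open whether the DiPerna--Lions theorem extends to large three-dimensional data that have no limit at infinity, or a limit that is not an equilibrium, or that converge to an equilibrium arbitrarily slowly. For the Navier--Stokes equations the corresponding extension of Leray's theorem holds for data whose oscillation vanishes at infinity, as shown by Kwon and Tsai \cite{KT}. It is based on the local energy inequality. The Boltzmann equation has no such tool, because the fluxes of energy and entropy are not controlled by the energy and the entropy. Our purpose is to prove the extension nevertheless.

To state the results we need some definitions. All functions are Borel. We set
$$
\jb v:=(1+|v|^2)^{\frac12},\qquad M_a(v):=e^{-a\jb v^2},\qquad \|\phi\|_a:=\sup|\phi|/M_a,
$$
where the supremum is taken over all the variables of $\phi$. By $|x-x_0|$ we mean the distance in $\Omega$, and $S(t)\phi(x,v):=\phi(x-tv,v)$.

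A \emph{bounded solution} on $[0,T]$ with datum $g_0$ is a function $g\ge0$ such that $\|g\|_a<\infty$ for some $a>0$ and, at every point,
$$
g(t)=S(t)g_0+\int_0^tS(t-\tau)Q(g(\tau))\,d\tau .
$$
A \emph{renormalized solution} on $[0,T)$ is a function $0\le f\in C([0,T);L^1_{loc}(\Omega\times\R^3))$ with $f(0)=f_0$, such that $Q^\pm(f,f)/(1+f)\in L^1_{loc}([0,T)\times\Omega\times\R^3)$ and, in the sense of distributions,
\begin{equation}\label{REN}
(\partial_t+v\cdot\nabla_x)\log(1+f)=\frac{Q(f)}{1+f}.
\end{equation}
Finally, we set $\eta(z):=(1+z)\log(1+z)-z$ and
$$
\E_b(w):=\int_{\Omega\times\R^3}M_b\,\eta\big(|w|/M_b\big)\,dx\,dv .
$$
We call $w$ a \emph{perturbation of finite entropy} if $\E_b(w)<\infty$ for some $b>0$.

\begin{tho}\label{MAIN}
Let $G=G(x,v)$ satisfy $0\le G\le KM_a$ for some $K,a>0$, and
\begin{equation}\label{OSC}
\lim_{|x|\to\infty}\ \sup_{|y|\le1,\ v\in\R^3}|G(x+y,v)-G(x,v)|=0 .
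\end{equation}
Let $f_0\ge0$ be such that $f_0-G$ is a perturbation of finite entropy. Then problem \eqref{BE} has a renormalized solution $f$ on $[0,\infty)$. For all $T>0$,
\begin{equation}\label{LOC}
\sup_{t\le T,\ x_0\in\Omega}\ \int_{|x-x_0|<1}\int_{\R^3}f\,\big(\jb v^2+\log^+f\big)\,dv\,dx<\infty .
\end{equation}
Moreover, let $H[\phi]$ denote the spatially homogeneous solution with datum $\phi$. Then, for all $t\ge0$,
\begin{equation}\label{INF}
\lim_{|x_0|\to\infty}\int_{|x-x_0|<1}\int_{\R^3}\big|f(t,x,v)-H[G(x_0,\cdot)](t,v)\big|\,dv\,dx=0 .
\end{equation}
\end{tho}

\begin{rem}
For the kernels \eqref{KER}, the choices $G=0$ and $G=M_a$ contain the data of finite mass, energy and entropy and the data of finite relative entropy (see Lemma \ref{CLASS}). The following choices are also admissible:
\begin{itemize}
\item[i.] $G=\big(1+1/\log(2+|x|)\big)M_a$ and $G=M_a/\log(2+|x|)$;
\item[ii.] any Maxwellian whose density $\rho\ge0$, velocity $u$ and temperature $\theta>0$ are continuous functions of $x/|x|$, with no restriction on their size;
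\item[iii.] any $G\le KM_a$ with $\sup_v|\nabla_xG|\to0$ at infinity, such as $(1+\sin\sqrt{|x|})\mathbf 1_{|v|\le1}$.
\end{itemize}
We do not obtain global existence for bounded data that violate \eqref{OSC}. We also make no claim of uniqueness, which can fail for renormalized solutions \cite{OA}.
\end{rem}

Theorem \ref{MAIN} is deduced from a result in which the background has no structure at all.

\begin{tho}\label{STAB}
Let $f_0\ge0$. Say that a bounded solution $g$ on $[0,T]$ is admissible if $f_0-g_0$ is a perturbation of finite entropy. Assume that admissible solutions exist, and let $T^*\in(0,\infty]$ be the supremum of the corresponding $T$. Then problem \eqref{BE} has a renormalized solution $f$ on $[0,T^*)$ that satisfies \eqref{LOC} for all $T<T^*$. For every admissible $g$ on $[0,T]$ with $\|g\|_a\le K$, and every $b>0$, this solution satisfies
\begin{equation}\label{ST}
\E_{b'}\big(f(t)-g(t)\big)\le C\,\E_b(f_0-g_0)\quad\mbox{for all }t\in[0,T),
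\end{equation}
where $b':=\min\{a/8,b/2\}$ and $C$ depends only on $a,b,K,T,B_0$.
\end{tho}

\begin{rem}
The usual relative entropy of $f$ with respect to $g$ is not suitable here. It involves $\log g$, on which we have no bound. Also, if $g$ is not a Maxwellian, its derivative contains a term quadratic in the density of $f$. Instead we take a Maxwellian $m\ge2g$, independent of $x$, and we use the entropy of $m+f-g$ relative to $m$. Where $f$ is large, the quadratic terms cancel as in the $H$-theorem. What remains is absorbed by letting the temperature of $m$ increase with time (section \ref{TRUNC}).

To obtain Theorem \ref{MAIN}, we remove from $G$ its part in a large ball. This is a perturbation of finite entropy. The rest has small oscillation everywhere, so it generates a bounded solution on an interval as long as we please (sections \ref{HOM} and \ref{WEAK}).

Several ingredients come from earlier work. For viscous flows, a regular field that carries the behaviour at infinity is subtracted in \cite{MS,KT}, and a splitting that depends on the final time is used in \cite{LR}. Time-dependent Maxwellian weights are classical, see \cite{KS,AMUXY}. The comparison with homogeneous solutions is the idea of \cite{AEP}. A different modification of the relative entropy at large values is used by Fischer \cite{F} for reaction--diffusion systems. The passage to the limit follows \cite{DL,L2}; we give it in full, since only local bounds are available.
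\end{rem}

\section{Notation and preliminary lemmas}

The letters $c,C$ denote constants that may change from line to line and may always depend on $B_0$. For $z>-1$ we set $\zeta(z):=z-\log(1+z)\ge0$. For $m>0$ and $z=w/m$ we have
\begin{equation}\label{DER}
\frac{\partial}{\partial w}\big[m\eta(w/m)\big]=\log(1+z),\qquad \frac{\partial}{\partial m}\big[m\eta(w/m)\big]=-\zeta(z).
\end{equation}

\begin{lemma}\label{ELEM}
We have $\eta(|z|)\le\eta(z)$ for $z\ge-1$, and $\eta(\lambda z)\le\lambda^2\eta(z)$ for $z\ge0$, $\lambda\ge1$. For $z\ge-\frac12$,
$$
\eta(z)\le3\eta(|z|),\qquad \min\{|z|,z^2\}\le4\zeta(z)\le8\eta(z),\qquad|\log(1+z)|\le2|z| .
$$
\end{lemma}

\begin{proof}
The functions $\eta$ and $\zeta$ vanish at $0$ together with their first derivatives, and $\eta''=(1+z)^{-1}$, $\zeta''=(1+z)^{-2}$. Comparing second derivatives gives all the inequalities that involve $\eta$. The lower bound for $\zeta$ holds because $\zeta(z)/z^2$ decreases, $\zeta(z)/z$ increases and $\zeta(1)>\frac14$. The last inequality follows from the mean value theorem.
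\end{proof}

\begin{lemma}\label{CLASS}
The perturbations of finite entropy form a vector space. It contains every $w$ such that $|w|(\jb v^2+\log^+|w|)\in L^1(\Omega\times\R^3)$. It contains $f_0-G$ whenever $0\le G\le KM_a$ and $f_0\log(f_0/G)-f_0+G\in L^1(\Omega\times\R^3)$.
\end{lemma}

\begin{proof}
By \eqref{DER}, $\E_b(w)$ is nondecreasing in $b$. By convexity and Lemma \ref{ELEM}, $\E_b(w_1+w_2)\le2\E_b(w_1)+2\E_b(w_2)$. This gives the first claim. The second follows from
$$
M_b\eta(|w|/M_b)\le|w|\log(1+|w|/M_b)\le|w|\big(\log(1+|w|)+b\jb v^2\big).
$$
For the third we may take $K\ge1$. With $w=f_0-G$, \eqref{DER} and Lemma \ref{ELEM} give
$G\eta(w/G)\ge KM_a\eta\big(w/(KM_a)\big)\ge K^{-1}M_a\eta(|w|/M_a)$.
\end{proof}

For $1\le n\le\infty$ we set $B_n:=B\,\mathbf 1_{|v|^2+|v_*|^2\le n^2}$, and we denote by $Q_n,Q_n^\pm,L_n$ the operators with kernel $B_n$. On the support of $B_n$ all four velocities have modulus at most $n$. The measure $d\nu_n:=B_n\,dv\,dv_*d\sigma$ is invariant under the exchange of $(v,v')$ with $(v_*,v'_*)$, and under the exchange of $(v,v_*)$ with $(v',v'_*)$. Hence, for $n<\infty$ and locally bounded $f,\phi$,
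\begin{equation}\label{WF}
\int Q_n(f)\phi\,dv=\frac12\int ff_*(\phi'+\phi'_*-\phi-\phi_*)\,d\nu_n .
\end{equation}

\begin{lemma}\label{COLL}
Let $\alpha\ge a>0$. For functions $\phi,\psi$ and $F\ge0$ of the variable $v$, we have
\begin{align}
&|Q^\pm_n(\phi,\psi)|\le c(a)\jb vM_\alpha\|\phi\|_\alpha\|\psi\|_\alpha,\label{C1}\\
&\|Q(\phi)-Q_n(\phi)\|_{a/2}\le c(a)e^{-an^2/4}\|\phi\|_a^2,\label{C2}\\
&\int(1+|v-v_*|)F'F'_*\,dv_*d\sigma\le c\,\jb v\,(\sup F)\int\jb uF(u)\,du .\label{C3}
\end{align}
\end{lemma}

\begin{proof}
Estimates \eqref{C1} and \eqref{C2} follow from $M_\alpha(v')M_\alpha(v'_*)=M_\alpha(v)M_\alpha(v_*)$ and $B\le2B_0\jb v\jb{v_*}$. For \eqref{C2} we also use that
$$M_a(v)M_a(v_*)\le e^{-an^2/4}M_{3a/4}(v)M_{3a/4}(v_*)\quad\mbox{if }|v|^2+|v_*|^2>n^2 .$$

Estimate \eqref{C3} is of the type used in \cite{A}. Fix $v$ and $\sigma$, and set $\xi:=v-v_*$. On the half-space $\xi\cdot\sigma\ge0$, consider the map $\xi\mapsto v-v'_*=\frac12(\xi+|\xi|\sigma)$. It is injective, its Jacobian is $\frac18(1+\sigma\cdot\xi/|\xi|)\ge\frac18$, and $|\xi|\le\sqrt2\,|v-v'_*|$. There we bound $F'$ by $\sup F$ and take $u=v'_*$ as the new variable. On the other half-space we exchange the roles of $v'$ and $v'_*$.
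\end{proof}

Given $a,A,T>0$, we shall use the weight
$$
p(t,v):=e^{\lambda t}M_{\alpha(t)}(v),\qquad\alpha(t):=a\Big(1-\frac t{2T}\Big),\qquad\lambda:=\frac{2TA^2}a .
$$
It satisfies $p_t=\big(\lambda+\frac a{2T}\jb v^2\big)p\ge2A\jb vp$. Therefore, for $t\in[0,T]$,
\begin{equation}\label{WEI}
M_a\le p\le e^{\lambda T}M_{a/2},\qquad\int_0^tA\jb vp(\tau,v)\,d\tau\le\tfrac12\,p(t,v).
\end{equation}
We write $[\phi]:=\sup|\phi|/p$. We also set
$$\widetilde Q_n(\phi):=Q^+_n(|\phi|,|\phi|)-\phi L_n\phi .$$
If $Q_n$ is replaced by $\widetilde Q_n$, a solution satisfies $\phi_t+v\cdot\nabla_x\phi+(L_n\phi)\phi\ge0$ along each characteristic. So it is nonnegative if its datum is, and then it also solves the equation with $Q_n$.

\begin{lemma}\label{PERT}
Given $a,K,T>0$, there exist $\vep_0,C>0$ with the following property. Let $1\le n\le\infty$ and $g_0\ge0$. Let $h\ge0$ be defined on $[0,T]\times\Omega\times\R^3$, with $\|h\|_a\le K$, and set
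$$
r(t):=h(t)-S(t)g_0-\int_0^tS(t-\tau)Q_n(h(\tau))\,d\tau .
$$
If $\|r\|_a\le\vep_0$, then the equation with kernel $B_n$ has a bounded solution $g$ on $[0,T]$ with datum $g_0$, and $\|g-h\|_{a/2}\le C\|r\|_a$. If $g_0$ and $h$ are independent of $x$, so is $g$. Moreover, two bounded solutions with the same kernel and the same datum coincide.
\end{lemma}

\begin{proof}
Take the weight $p$ with $A:=4c(a/2)(K+1)$, and set
$$\mathcal T\phi(t):=S(t)g_0+\int_0^tS(t-\tau)\widetilde Q_n(\phi(\tau))\,d\tau .$$
Suppose that $|\phi|,|\psi|\le(K+1)M_{\alpha(t)}$. Then \eqref{C1} gives $|\widetilde Q_n(\phi)-\widetilde Q_n(\psi)|\le A\jb vp\,[\phi-\psi]$. By \eqref{WEI},
$$[\mathcal T\phi-\mathcal T\psi]\le\tfrac12[\phi-\psi].$$
Since $a$ and $K$ are arbitrary, this proves uniqueness.

The estimate applies on the ball $[\phi-h]\le e^{-\lambda T}$, and $[\mathcal Th-h]=[r]\le\|r\|_a$. With $\vep_0:=\frac12e^{-\lambda T}$, the map $\mathcal T$ is therefore a contraction of this ball. Its fixed point $g$ is nonnegative and satisfies $[g-h]\le2\|r\|_a$. If $g_0$ and $h$ are independent of $x$, so are the iterates $\mathcal T^jh$.
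\end{proof}

We use the Dunford--Pettis theorem and the following consequence of Egorov's theorem. If $u_n\rightharpoonup u$ in $L^1$, and $\psi_n\to\psi$ a.e. with $\psi_n$ uniformly bounded, then $u_n\psi_n\rightharpoonup u\psi$ in $L^1$. The only other result that we use without proof is the following one; see \cite{GLPS} and \cite[Section IV]{DL}.

\begin{lemma}[Velocity averaging]\label{AV}
Assume that $\{u_n\}$ and $\{(\partial_t+v\cdot\nabla_x)u_n\}$ are weakly relatively compact in $L^1$ of each compact subset of $(0,T)\times\Omega\times\R^3$. Then, for every bounded $\psi(v)$ with compact support, $\{\int u_n\psi\,dv\}$ is relatively compact in $L^1_{loc}((0,T)\times\Omega)$.
\end{lemma}

\section{The spatially homogeneous problem}\label{HOM}

For hard potentials, Maxwellian upper bounds uniform in time are proved in \cite{GPV}. We need only a finite interval. However, our constants must be uniform over all the data below a given Maxwellian, vacuum included, so we give a direct proof.

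\begin{tho}\label{THOM}
Given $a,K,T>0$, there exist $a_1\in(0,a/2]$ and $K_1>0$ with the following property. Every $\phi=\phi(v)$ with $0\le\phi\le KM_a$ is the datum of a unique bounded solution $H[\phi]$ on $[0,T]$, which is independent of $x$. For any two such data,
\begin{equation}\label{HB}
\|H[\phi]\|_{a_1}\le K_1,\qquad\|H[\phi]-H[\psi]\|_{a_1}\le K_1\big(\sup|\phi-\psi|\big)^{\frac12}.
\end{equation}
\end{tho}

\begin{proof}
Let $n<\infty$. The operator $\widetilde Q_n$ is Lipschitz on bounded sets of the space of bounded functions. So the problem $g_t=Q_n(g)$, $g(0)=\phi$, has a nonnegative solution for as long as $\sup g$ remains bounded. This solution conserves mass and equals $\phi$ for $|v|>n$. We estimate it for $t\le T$, independently of $n$.

\emph{An exponential moment.} Set $Z_0:=K\int|v|^2e^{-a|v|^2/2}dv$. Choose $\gamma_0\in(0,\min\{1,a/2\}]$ so small that $24\pi B_0Z_0T\sqrt{\gamma_0}\le1$. Define
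$$
\gamma(t):=\gamma_0\Big(1-\frac t{2T}\Big),\quad\varphi:=e^{\gamma|v|^2}-1,\quad X:=\int g\varphi\,dv,\quad Z:=\int g|v|^2e^{\gamma|v|^2}dv .
$$
Conservation of energy in a collision gives
$$\varphi'+\varphi'_*-\varphi-\varphi_*=\varphi\varphi_*-\varphi'\varphi'_*\le\varphi\varphi_* .$$
Since $1-e^{-s}\le\min\{s,\sqrt s\}$, we have $X\le\gamma Z$ and $\int|v|g\varphi\,dv\le\sqrt\gamma\,Z$. Hence \eqref{KER} and \eqref{WF} give
$$
\frac{dX}{dt}\le-\frac{\gamma_0}{2T}Z+2\pi B_0X\Big(X+2\int|v|g\varphi\,dv\Big)\le\Big(6\pi B_0\sqrt{\gamma_0}\,X-\frac{\gamma_0}{2T}\Big)Z .
$$
The right-hand side is nonpositive while $X\le2\gamma_0Z_0$. Since $X(0)\le\gamma_0Z_0$, we get $X(t)\le\gamma_0Z_0$. Adding the mass, we obtain
\begin{equation}\label{MOM}
\int g\,e^{\gamma_0|v|^2/2}\,dv\le C .
\end{equation}

\emph{The pointwise bound.} Take the weight $p$ with $\gamma_0/4$ in place of $a$, and set $F:=g/M_{\alpha(t)}$. Then $g'g'_*\le M_\alpha F'F'_*$, and $\int\jb uF\,du\le C$ by \eqref{MOM}. By \eqref{C3},
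$$
g_t\le Q_n^+(g,g)\le A\jb vM_\alpha\sup_vF=A\jb v\,p\,\sup_v(g/p),
$$
where $A$ depends only on $a,K,T,B_0$. We use this $A$ in the definition of $p$. On every compact interval of existence $[g]$ is finite, and \eqref{WEI} gives $[g]\le K+\frac12[g]$. So $g$ exists on $[0,T]$, and $\|g\|_{\gamma_0/8}\le2Ke^{\lambda T}$.

\emph{Removal of the truncation.} We apply Lemma \ref{PERT} with the kernel $B$, the exponent $\gamma_0/16$ and $h=g$. By \eqref{C2}, the residual tends to zero as $n\to\infty$. We obtain $H[\phi]$, with $\|H[\phi]\|_{\gamma_0/32}\le C$.

Finally, let $\delta:=\sup|\phi-\psi|$, so that $|\phi-\psi|\le\sqrt{K\delta}\,M_{a/2}$. If $\delta$ is small, Lemma \ref{PERT} with $h=H[\phi]$ and $g_0=\psi$ gives the second estimate in \eqref{HB}, with $a_1:=\gamma_0/64$. Otherwise that estimate follows from the first one.
\end{proof}

\section{A weakly inhomogeneous problem}\label{WEAK}

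\begin{tho}\label{TWEAK}
Given $a,K,T>0$, there exist $\delta_0,a_2,C>0$ with the following property. Assume that $0\le g_0\le KM_a$ and
\begin{equation}\label{SMO}
|g_0(x+y,v)-g_0(x,v)|\le\delta\le\delta_0\quad\mbox{for all }x,\ v\mbox{ and }|y|\le1 .
\end{equation}
Then $g_0$ is the datum of a bounded solution $g$ on $[0,T]$. Moreover,
\begin{equation}\label{CLO}
\big|g(t,x,v)-H[g_0(x_0,\cdot)](t,v)\big|\le C\sqrt\delta\,M_{a_2}(v)\quad\mbox{if }|x-x_0|\le1 .
\end{equation}
\end{tho}

\begin{proof}
Let $\hat x$ be a Borel choice of a point with integer coordinates such that $|x-\hat x|\le1$. Set $h(t,x,v):=H[g_0(\hat x,\cdot)](t,v)$. Iterating \eqref{SMO}, we get
$$|g_0(x_1,v)-g_0(x_2,v)|\le(1+|x_1-x_2|)\delta .$$
Hence \eqref{HB} gives $\|h\|_{a_1}\le K_1$ and, for all $x\in\Omega$ and $y\in\R^3$,
\begin{equation}\label{MODH}
\|h(\cdot,x+y,\cdot)-h(\cdot,x,\cdot)\|_{a_1}\le K_1\sqrt{(3+|y|)\delta}\,.
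\end{equation}
The residual of $h$ in Lemma \ref{PERT} is
\begin{multline*}
r(t,x,v)=g_0(\hat x,v)-g_0(x-tv,v)\\+\int_0^t\big[Q(h)(\tau,x,v)-Q(h)(\tau,x-(t-\tau)v,v)\big]d\tau .
\end{multline*}
The first difference is bounded by $\sqrt{K(2+T|v|)\delta}\,M_{a/2}$. We estimate the integral by \eqref{C1} and \eqref{MODH}. This gives $|r|\le C\sqrt\delta\,\jb v^{3/2}M_{a_1}$, so that $\|r\|_{a_1/2}\le C\sqrt\delta$.

For small $\delta_0$, Lemma \ref{PERT} provides $g$, with $\|g-h\|_{a_2}\le C\sqrt\delta$ and $a_2:=a_1/4$. Estimate \eqref{CLO} follows from this and from \eqref{HB}, because $|\hat x-x_0|\le2$.
\end{proof}

\section{A truncated problem with large data}\label{TRUNC}

For $f_0\ge0$ and $n\in\mathbb N$ we consider the problem
\begin{equation}\label{TP}
f^n_t+v\cdot\nabla_xf^n=N_n[f^n]\,Q_n(f^n),\qquad f^n(0)=\min\{f_0,n\},
\end{equation}
where
$$
N_n[\phi]:=\frac n{\max\{n,\int_{|v|\le n}|\phi|\,dv\}}\in(0,1].
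$$
Note that this problem makes no reference to a background.

\begin{lemma}
Problem \eqref{TP} has a solution $f^n\ge0$, along every characteristic, which is bounded on $[0,T]\times\Omega\times\R^3$ for all $T>0$.
\end{lemma}

\begin{proof}
The map $\phi\mapsto N_n[\phi]\widetilde Q_n(\phi)$ is Lipschitz on bounded sets for the supremum norm. So a local solution exists, and it is nonnegative. Estimate \eqref{C3} with $F=f^n\mathbf 1_{|v|\le n}$ gives $N_n[f^n]Q_n^+(f^n,f^n)\le C(n)\sup f^n$. By Gronwall's lemma the solution is global.
\end{proof}

The next lemma is the main estimate of the paper. It concerns functions of $v$ alone.

\begin{lemma}\label{KEY}
Let $m=K'M_\alpha$, with $K'\ge1$ and $\alpha\ge b'>0$. Let $f\ge0$ be bounded and let $0\le g\le m/2$. Set
$$
z:=\frac{f-g}m,\qquad\hat f:=m+f-g,\qquad N:=N_n[f],\qquad\kappa:=\int_{|v|\le n}\jb v\,m\,\zeta(z)\,dv .
$$
Further, set
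$$
Y:=\frac{\hat f'\hat f'_*}{\hat f\hat f_*},\qquad s:=\max\{|z|,|z_*|,|z'|,|z'_*|\},
$$
$$
D(v):=N\int B_n\mathbf 1_{s>1}\,f'f'_*\,\zeta(Y^{-1}-1)\,dv_*d\sigma\ge0 .
$$
There exist $n_0$ and $C_0$, depending only on $K',b',B_0$, such that for $n_0\le n<\infty$
\begin{equation}\label{KEY1}
\int\big[NQ_n(f)-Q_n(g)\big]\log(1+z)\,dv+\frac12\int D\,dv\le C_0\,\kappa .
\end{equation}
Moreover, for all $\Lambda\ge16$,
\begin{equation}\label{KEY2}
NQ_n^+(f,f)\le\Lambda\,\hat f\,L_n\hat f+\frac D{\log\Lambda-1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $z\ge-\frac12$, $\hat f=m(1+z)$ and $f\le\hat f\le f+m$. Set $\mu:=mm_*=m'm'_*$. Then
$$Y=\frac{(1+z')(1+z'_*)}{(1+z)(1+z_*)},$$
and $|\log Y|\le8s$ by Lemma \ref{ELEM}. The exchange of $(v,v_*)$ with $(v',v'_*)$ preserves $s$ and turns $Y$ into $Y^{-1}$. So, by \eqref{WF}, twice the left-hand side of \eqref{KEY1} equals $I_1+I_2+I_3$, where
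\begin{align*}
I_1&:=N\int_{s>1}ff_*\big[\log Y+\zeta(Y-1)\big]\,d\nu_n,\\
I_2&:=-\int_{s>1}gg_*\log Y\,d\nu_n,\\
I_3&:=\int_{s\le1}\big[N(ff_*-gg_*)-(1-N)gg_*\big]\log Y\,d\nu_n .
\end{align*}

In $I_1$ the bracket equals $Y-1$, and $ff_*Y\le\hat f'\hat f'_*$. Using the same exchange again, we get
$$
I_1\le N\int_{s>1}(\hat f'\hat f'_*-ff_*)\,d\nu_n=N\int_{s>1}(\hat f\hat f_*-ff_*)\,d\nu_n .
$$
Here the terms quadratic in $f$ cancel. Indeed, for $s>1$,
$$\hat f\hat f_*-ff_*\le m\hat f_*+m_*\hat f=\mu(2+z+z_*)\le4\mu s .$$
Since $gg_*\le\mu/4$, we also have $|gg_*\log Y|\le2\mu s$. Therefore
$$I_1+I_2\le6\int_{s>1}\mu s\,d\nu_n .$$

For $s\le1$ we have $|ff_*-gg_*|\le\mu\big(\frac12|z|+\frac12|z_*|+|zz_*|\big)\le2\mu s$. Hence
$$I_3\le16\int_{s\le1}\mu s^2\,d\nu_n+2(1-N)\int\mu\,d\nu_n .$$
By Lemma \ref{ELEM}, $\min\{s,s^2\}\le4\big(\zeta(z)+\zeta(z_*)+\zeta(z')+\zeta(z'_*)\big)$. These four terms have the same integral with respect to $\mu\,d\nu_n$, and $L_nm\le C\jb v$. We conclude that
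$$
I_1+I_2+I_3\le C\kappa+C(1-N).
$$
If $N<1$, then
$$n<\int_{|v|\le n}f\,dv\le\int_{|v|\le n}m(1+|z|)\,dv\le2\int m\,dv+4\kappa .$$
For $n\ge n_0$ this forces $\kappa\ge1$. So $1-N\le\kappa$ in all cases, and \eqref{KEY1} follows.

For \eqref{KEY2} we split the gain term, as in \cite{DL}. Where $Y\le\Lambda$ we have $f'f'_*\le\Lambda\hat f\hat f_*$. Where $Y>\Lambda$ we have $\zeta(Y^{-1}-1)\ge\log\Lambda-1$. There we also have $s>1$, because $s\le1$ implies $Y\le16$.
\end{proof}

\begin{tho}\label{TAPR}
Let $g$ be a bounded solution on $[0,T]$ with $\|g\|_a\le K$ and $\E_b(f_0-g_0)<\infty$. Set $b':=\min\{a/8,b/2\}$. For all large $n$ there exist functions $g^n$ and $D_n\ge0$, with $\|g^n-g\|_{a/4}\to0$, such that
\begin{equation}\label{AP1}
\sup_{t\le T}\E_{b'}\big(f^n(t)-g^n(t)\big)+\int_0^T\!\!\int_{\Omega\times\R^3}D_n\le C\,\E_b(f_0-g_0),
\end{equation}
where $C$ depends only on $a,b,K,T,B_0$. Moreover, with a constant $C_1$ independent of $n$,
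\begin{equation}\label{AP2}
\sup_{t\le T,\ x_0\in\Omega}\ \int_{|x-x_0|<1}\int f^n\big(\jb v^2+\log^+f^n\big)\,dv\,dx\le C_1 .
\end{equation}
Finally, set $\varrho_n:=\int\jb vf^n\,dv$. For all $\Lambda\ge16$,
\begin{equation}\label{AP3}
N_n[f^n]\,Q^+_n(f^n,f^n)\le C_1\Lambda\jb v(1+f^n)(1+\varrho_n)+\frac{D_n}{\log\Lambda-1}.
\end{equation}
\end{tho}

\begin{proof}
We apply Lemma \ref{PERT} with the kernel $B_n$, the exponent $a/2$ and $h=g$. By \eqref{C2}, for large $n$ we obtain a bounded solution $g^n$ of $g^n_t+v\cdot\nabla_xg^n=Q_n(g^n)$ with datum $g_0$, and $\|g^n-g\|_{a/4}\to0$. Define
$$
K':=2(K+1),\qquad m(t,v):=K'M_{b'(2-t/T)}(v).
$$
Then $m_t=\frac{b'}T\jb v^2m$, and $0\le g^n\le m/2$ for large $n$. At each $(t,x)$, let $z,\hat f,D_n$ be the quantities of Lemma \ref{KEY} that correspond to $f^n,g^n,m$. Set $\Psi:=m\eta(z)$. By \eqref{DER}, along characteristics,
\begin{equation}\label{EQP}
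\Psi_t+v\cdot\nabla_x\Psi=\big[N_n[f^n]Q_n(f^n)-Q_n(g^n)\big]\log(1+z)-\frac{b'}T\jb v^2m\zeta(z).
\end{equation}

For $|v|>n$ the collision terms vanish, so $\Psi$ does not increase along characteristics. For $|v|\le n$ the function $\Psi$ and the right-hand side of \eqref{EQP} are bounded. For $\vep>0$ set
$$E_\vep(t):=\int_\Omega\int_{|v|\le n}e^{-\vep|x|}\Psi\,dv\,dx<\infty .$$
We integrate \eqref{EQP} with this weight and use \eqref{KEY1}. We also use the inequality
$$
\Big(C_0\jb v-\frac{b'}T\jb v^2\Big)m\zeta(z)\le\frac{C_0^2T}{4b'}\,m\zeta(z)\le C_2\Psi,\qquad C_2:=\frac{C_0^2T}{2b'} .
$$
This gives
$$
E_\vep(t)+\frac12\int_0^t\!\!\int_{\Omega\times\R^3}e^{-\vep|x|}D_n\le E_\vep(0)+(C_2+\vep n)\int_0^tE_\vep(\tau)\,d\tau .
$$
We apply Gronwall's lemma, let $\vep\to0$ with $n$ fixed, and add the region $|v|>n$. For $t\le T$ we get
\begin{equation}\label{GRO}
\int_{\Omega\times\R^3}\Psi(t)+\frac12\int_0^t\!\!\int_{\Omega\times\R^3}D_n\le e^{C_2T}\int_{\Omega\times\R^3}\Psi(0).
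\end{equation}

For $n\ge K$ we have $|f^n(0)-g_0|\le|f_0-g_0|$. Also $m(0)\ge M_b$ and $m(t)\le K'M_{b'}$. So \eqref{DER} and Lemma \ref{ELEM} give
$$\int\Psi(0)\le3\E_b(f_0-g_0),\qquad\E_{b'}\big(f^n(t)-g^n(t)\big)\le K'\int\Psi(t).$$
This proves \eqref{AP1}.

Next we use Young's inequality $(1+z)\theta\le\eta(z)+e^\theta$ with $\theta=\frac{b'}2\jb v^2$. We also use $\hat f\log(\hat f/m)\le\Psi+\hat f$ and $m\le K'$. We obtain
$$
\tfrac{b'}2\jb v^2\hat f\le\Psi+K'M_{b'/2},\qquad\hat f\log^+\hat f\le\Psi+(1+\log K')\hat f .
$$
Since $f^n\le\hat f$, estimate \eqref{AP2} follows from \eqref{GRO}. Estimate \eqref{AP3} follows from \eqref{KEY2} and $\hat f\le f^n+m$.
\end{proof}

\section{Proof of Theorems \ref{MAIN} and \ref{STAB}}

\subsection{Passage to the limit: proof of Theorem \ref{STAB}}

Let $f^n$ be the solutions of \eqref{TP}, and write $N_n:=N_n[f^n]$. Theorem \ref{TAPR} applies on $[0,T]$ for each $T<T^*$. We argue on one such interval and on a compact set $\mathcal K\subset\Omega$. A diagonal procedure then gives a single subsequence for all of them.

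\medskip\noindent\emph{1) The limit $f$.} By \eqref{AP2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{TAIL}
\lim_{R\to\infty}\ \sup_{n,\ t\le T}\ \int_{\mathcal K\times\R^3}\jb vf^n\,\big(\mathbf 1_{f^n>R}+\mathbf 1_{|v|>R}\big)\,dx\,dv=0 .
\end{equation}
In particular, $\{\varrho_n\}$ is equi-integrable on $(0,T)\times\mathcal K$. For $\delta=1,\frac12,\frac13,\dots$ we set
$$
\beta_\delta(u):=\frac u{1+\delta u},\qquad q^\pm_{n,\delta}:=\beta_\delta'(f^n)\,N_nQ_n^\pm(f^n,f^n).
$$
Then $(\partial_t+v\cdot\nabla_x)\beta_\delta(f^n)=q^+_{n,\delta}-q^-_{n,\delta}$. Since $\beta'_\delta\le1$ and $u\beta_\delta'(u)\le\beta_\delta(u)$, from \eqref{KER} and \eqref{AP3} we get
\begin{equation}\label{QB}
\begin{aligned}
0\le q^-_{n,\delta}&\le C\jb v\,\beta_\delta(f^n)\,\varrho_n,\\
0\le q^+_{n,\delta}&\le C\Lambda\jb v\big(1+\beta_\delta(f^n)\big)(1+\varrho_n)+\frac{D_n}{\log\Lambda-1}.
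\end{aligned}
\end{equation}
Here $\beta_\delta\le1/\delta$, the sequence $\{D_n\}$ is bounded in $L^1$, and $\Lambda$ is arbitrarily large. So, for fixed $\delta$, the sequences $\{q^\pm_{n,\delta}\}$ are equi-integrable on compact subsets of $[0,T]\times\Omega\times\R^3$. Along a subsequence they converge weakly in $L^1_{loc}$ to limits $q^\pm_\delta$, for all $\delta$. Therefore, for every $t\le T$,
\begin{equation}\label{FD}
\beta_\delta(f^n(t))\rightharpoonup f_\delta(t):=S(t)\beta_\delta(f_0)+\int_0^tS(t-\tau)\big(q_\delta^+-q_\delta^-\big)(\tau)\,d\tau .
\end{equation}

We have $0\le u-\beta_\delta(u)\le\delta Ru+u\mathbf 1_{u>R}$. By \eqref{TAIL}, $f^n(t)-\beta_\delta(f^n(t))$ tends to zero in $L^1(\mathcal K\times\R^3)$ as $\delta\to0$, uniformly in $n$ and $t$. Hence $f_\delta$ increases to a limit $f$, and the convergence takes place in $C([0,T];L^1_{loc})$. Moreover, $f(0)=f_0$ and $f^n(t)\rightharpoonup f(t)$ in $L^1(\mathcal K\times\R^3)$ for every $t$.

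The functionals in \eqref{AP2} and \eqref{AP1} are convex. By weak lower semicontinuity we obtain \eqref{LOC} and \eqref{ST}. Since $f^n$ does not depend on $g$, estimate \eqref{ST} holds for all admissible $g$ at once.

\medskip\noindent\emph{2) Velocity averages.} Lemma \ref{AV} applies to $\beta_\delta(f^n)$. Using the uniform approximation above and \eqref{TAIL}, we get
\begin{equation}\label{AVE}
\int f^n\psi\,dv\to\int f\psi\,dv\ \mbox{ in }L^1((0,T)\times\mathcal K),\quad\mbox{if }|\psi(v)|\le C\jb v .
\end{equation}
In particular $\varrho_n\to\varrho:=\int\jb vf\,dv$ in $L^1$ and, along a subsequence, a.e. It follows that $N_n\to1$ a.e.

\medskip\noindent\emph{3) The collision terms.} Set
$$P_n:=\frac{\jb v\jb{v_*}f^nf^n_*}{1+\varrho_n},\qquad P:=\frac{\jb v\jb{v_*}ff_*}{1+\varrho}.$$
The function $P_n$ is symmetric in $v,v_*$, and $\int P_n\,dv_*\le\jb vf^n$. So \eqref{TAIL} shows that $\{P_n\}$ is weakly relatively compact in $L^1((0,T)\times\mathcal K\times\R^6)$. Testing with products $\varphi(t,x)\psi_1(v)\psi_2(v_*)$ of bounded functions and using \eqref{AVE}, we see that $P_n\rightharpoonup P$.

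Let $A_n^\pm:=N_nQ^\pm_n(f^n,f^n)/(1+\varrho_n)$. For a bounded $\varphi(t,x,v)$ with compact support,
$$
\int A_n^+\varphi=\int P_n\Phi_n,\qquad\Phi_n:=\frac{N_n}{\jb v\jb{v_*}}\int_{S^2}B_n\,\varphi(t,x,v')\,d\sigma .
$$
The same identity holds for $A_n^-$, with $v$ in place of $v'$. The functions $\Phi_n$ are uniformly bounded. They converge a.e. to the same expression with $1$ and $B$ in place of $N_n$ and $B_n$. Hence
$$A_n^\pm\rightharpoonup\frac{Q^\pm(f,f)}{1+\varrho}\quad\mbox{in }L^1_{loc}.$$
In particular, the sequences $\{A_n^\pm\}$ are locally equi-integrable.

On the other hand, $\beta_\delta'(f^n)A_n^\pm\rightharpoonup q_\delta^\pm/(1+\varrho)$, and
$$0\le\big(1-\beta'_\delta(f^n)\big)A_n^\pm\le\big(2\delta R+\mathbf 1_{f^n>R}\big)A_n^\pm .$$
Choosing first $R$ large and then $\delta$ small, we make the right-hand side small in $L^1_{loc}$, uniformly in $n$. Thus $q^\pm_\delta/(1+\varrho)\to Q^\pm(f,f)/(1+\varrho)$ in $L^1_{loc}$. Since $q_\delta^\pm$ is monotone in $\delta$, we conclude that
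\begin{equation}\label{AE}
q_\delta^\pm\to Q^\pm(f,f)\quad\mbox{a.e., as }\delta\to0 .
\end{equation}

\medskip\noindent\emph{4) The equation.} By \eqref{FD}, $f_\delta$ is absolutely continuous along almost every characteristic. Hence, in the sense of distributions,
\begin{equation}\label{RD}
(\partial_t+v\cdot\nabla_x)\log(1+f_\delta)=\frac{q^+_\delta-q^-_\delta}{1+f_\delta}.
\end{equation}
A subsequence of $\{D_n\}$ converges weakly to a finite measure. Let $D\in L^1$ be the density of its absolutely continuous part. We pass to the limit in \eqref{QB} with $\Lambda=16$, using the strong convergence of $\varrho_n$. Taking absolutely continuous parts, we get
$$
0\le\frac{q^\pm_\delta}{1+f_\delta}\le C\jb v(1+\varrho)+D .
$$
The right-hand side is locally integrable and does not depend on $\delta$. By \eqref{AE} and dominated convergence,
$$\frac{q_\delta^\pm}{1+f_\delta}\to\frac{Q^\pm(f,f)}{1+f}\quad\mbox{in }L^1_{loc}([0,T]\times\Omega\times\R^3).$$
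Letting $\delta\to0$ in \eqref{RD}, we obtain \eqref{REN}. This proves Theorem \ref{STAB}.\qed

\subsection{Global existence}

We turn to Theorem \ref{MAIN}. For $R\ge1$ we set
$$\chi_R(x):=\min\{1,(|x|/R-1)^+\},\qquad g_0^R:=\chi_RG .$$
The function $G-g_0^R$ is bounded by $KM_a$ and vanishes for $|x|\ge2R$. By Lemma \ref{CLASS}, $f_0-g_0^R$ is a perturbation of finite entropy. Moreover, $0\le g_0^R\le KM_a$, and the difference in \eqref{SMO} for $g_0^R$ is at most
$$
\delta_R:=\frac KR+\sup_{|x|\ge R,\ |y|\le1,\ v\in\R^3}|G(x+y,v)-G(x,v)| .
$$
By \eqref{OSC}, $\delta_R\to0$ as $R\to\infty$.

Let $T>0$ be arbitrary. For large $R$, Theorem \ref{TWEAK} gives a bounded solution $g^R$ on $[0,T]$ with datum $g_0^R$. This solution is admissible for $f_0$. Hence $T^*=\infty$, and Theorem \ref{STAB} gives a renormalized solution $f$ on $[0,\infty)$ that satisfies \eqref{LOC}.

\subsection{Behaviour at infinity}

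Fix $t\ge0$ and $T>t$, and let $g^R$ be as above. By \eqref{ST}, the function $w:=f(t)-g^R(t)$ satisfies $\E_{b'}(w)<\infty$ for some $b'>0$. By Lemma \ref{ELEM}, for all $\vep\in(0,1)$,
$$|w|\le\vep M_{b'}+8\vep^{-1}M_{b'}\,\eta\big(|w|/M_{b'}\big).$$
The last term is integrable on $\Omega\times\R^3$, and $\vep$ is arbitrary. Therefore
$$\lim_{|x_0|\to\infty}\int_{|x-x_0|<1}\int_{\R^3}|w|\,dv\,dx=0 .$$
For $|x_0|\ge2R$ we have $g_0^R(x_0,\cdot)=G(x_0,\cdot)$. By \eqref{CLO}, the upper limit of the integral in \eqref{INF} is then at most $C\sqrt{\delta_R}$, with $C$ independent of $R$. Letting $R\to\infty$ gives \eqref{INF}, and Theorem \ref{MAIN} is proved.\qed

\end{document}
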